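\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\uU}{\underline{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Instabilities near Equilibrium\\ in the Israel--Stewart Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
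\maketitle

\begin{abstract}
Hiscock, Lindblom and Olson gave conditions under which the Israel--Stewart
equations of relativistic dissipative fluids, linearized at an equilibrium, are
stable and causal. Nonlinear existence theorems have since been obtained for
fluids without diffusion. We prove that they do not extend to the complete
system. When shear viscosity and diffusion are both present, and for generic
transport coefficients, hyperbolicity fails on an open dense subset of a
neighborhood of the equilibrium. The periodic Cauchy problem is then strongly
ill-posed in all Sobolev and Gevrey spaces, for arbitrarily small perturbations
of the equilibrium. Without diffusion it is well posed near equilibrium in
$H^s$, $s>5/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Collisions of heavy ions produce a plasma of quarks and gluons which expands
like a viscous relativistic fluid. Its properties are inferred by comparing
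measurements with numerical solutions of fluid equations, so one wants a model
whose Cauchy problem is well posed. The relativistic Navier--Stokes equations of
Eckart and Landau are not causal. The usual remedy, due to M\"uller, Israel and
Stewart \cite{IS}, treats the dissipative fluxes as new unknowns which relax to
their Navier--Stokes values. Most computations use the form derived from the
Boltzmann equation by Denicol, Niemi, Moln\'ar and Rischke (DNMR) \cite{DNMR}.
When the plasma carries a net baryon charge, the diffusion of this charge is
included together with viscosity \cite{DGJ}.

We work in Minkowski space, with metric $g$ of signature $(-,+,+,+)$. The
unknowns are the energy and charge densities $X=(\rho,n)$, the velocity $u$ with
$u^\mu u_\mu=-1$, the bulk pressure $\Pi$, the diffusion current $J$ and the
shear stress $\pi$. The last two are orthogonal to $u$, and $\pi$ is symmetric
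and trace free. With $\Delta=g+u\otimes u$ and a pressure law $p=p(\rho,n)$, the
conservation laws are
\begin{equation}\label{cons}
\D_\mu(nu^\mu+J^\mu)=0,\qquad
\D_\mu\big(\rho u^\mu u^\nu+(p+\Pi)\Delta^{\mu\nu}+\pi^{\mu\nu}\big)=0 .
\end{equation}
Let $D=u^\mu\D_\mu$ and $\nabla^\mu=\Delta^{\mu\nu}\D_\nu$. Angular brackets
denote the projection on vectors, or on symmetric trace free tensors, orthogonal
to $u$. Set $\Theta=\nabla_\mu u^\mu$,
$\sigma^{\mu\nu}=\nabla^{\langle\mu}u^{\nu\rangle}$ and
$\omega^{\mu\nu}=\frac12(\nabla^\mu u^\nu-\nabla^\nu u^\mu)$. After division by
the relaxation times, the equations for the fluxes are
\begin{equation}\label{relax}
\left\{\begin{aligned}
&D\Pi+(\zeta_0+\zeta_1\Pi)\Theta+\zeta_2\pi^{\mu\nu}\sigma_{\mu\nu}
 +\ell_1\nabla_\mu J^\mu+\phi_1\cdot J^\mu\nabla_\mu X=f_1,\\
&DJ^{\langle\mu\rangle}+(\psi_0+\Pi\psi_1)\cdot\nabla^\mu X
 +\psi_2\cdot\pi^{\mu\nu}\nabla_\nu X+\ell_2\nabla^\mu\Pi\\
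&\qquad+\ell_3\Delta^\mu_\alpha\nabla_\nu\pi^{\nu\alpha}
 +(\lambda_1\Theta\Delta+\lambda_2\sigma+\lambda_3\omega)^{\mu\nu}J_\nu=f_2^\mu,\\
&D\pi^{\langle\mu\nu\rangle}+2(\eta_0+\eta_1\Pi)\sigma^{\mu\nu}
 +\eta_2\Theta\pi^{\mu\nu}
 +\pi_\alpha^{\langle\mu}(\eta_3\sigma+\eta_4\omega)^{\nu\rangle\alpha}\\
&\qquad+\ell_4\nabla^{\langle\mu}J^{\nu\rangle}
 +\phi_2\cdot J^{\langle\mu}\nabla^{\nu\rangle}X=f_3^{\mu\nu}.
\end{aligned}\right.
\end{equation}
The pressure and the transport coefficients are analytic functions of $X$, and
$\phi_i,\psi_i$ take values in $\RR^2$. The coefficients $\zeta_0$, $\eta_0$,
$\psi_0$ are proportional to the bulk viscosity, the shear viscosity and the
conductivity. The $f_i$ are analytic and contain no derivatives: they are
$-\Pi/\tau_\Pi$, $-J/\tau_J$, $-\pi/\tau_\pi$, plus terms quadratic in the
fluxes. This is the DNMR system, in which the terms of second order in the
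gradients are omitted, as is customary. The \emph{truncated} Israel--Stewart
system keeps only $\zeta_0$, $\eta_0$ and $\psi_0$.

We represent $J$ by a vector of $\RR^3$ and $\pi$ by a $3\times3$ matrix, using
the pure boost which brings $u$ to rest. The unknown is then
$U=(\rho,n,\Pi,u^1,u^2,u^3,J,\pi)\in\RR^{14}$. Let $h=\rho+p+\Pi$. We fix an
equilibrium $\uU=(\underline\rho,\underline n,0,\dots,0)$ at which
\begin{equation}\label{basic}
h>0,\qquad \eta_0>0,\qquad c_0^2:=\eta_0/h+\ell_3\ell_4/2>0 .
\end{equation}
The number $c_0>0$ is the speed of shear waves. Near $\uU$ the equations take
the form
\begin{equation}\label{sys}
\D_tU+\sum_{j=1}^3A_j(U)\D_jU=F(U)
\end{equation}
with analytic coefficients. We write $A(U,\xi)=\sum\xi_jA_j(U)$.

The linearization at $\uU$ is symmetric hyperbolic, causal and stable under
natural thermodynamic conditions \cite{HL1,Ol}. The nonlinear theory is more
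recent. With bulk viscosity alone, the Cauchy problem is well posed in Sobolev
spaces \cite{BDN}. With bulk and shear viscosity but no charge, \cite{BDHNR}
gives conditions for causality, which lead to solvability in Gevrey classes; see
the survey \cite{Di}. Strong hyperbolicity for viscous fluids whose charge does
not diffuse is studied in \cite{C2}, and causality for diffusion without
viscosity in \cite{C1}. Pathologies at \emph{large} heat flux were found in
\cite{HL2}. To our knowledge, it has remained open whether the system with both
shear viscosity and diffusion is hyperbolic and locally well posed, even near
equilibrium. We show that in general it is neither.

Our hypothesis, Assumption~\ref{ass}, says that three explicit numbers, computed
from the coefficients at $\uU$, are not zero. It holds outside a closed set of
coefficients of measure zero, so the conditions of linear stability and
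causality do not exclude it. When the $\ell_i$ and $\phi_2$ vanish, it means
that $c_0$ is not the speed of a longitudinal wave and that
\begin{equation}\label{explicit}
\frac{\D p}{\D n}\neq0,\qquad
c_0^2\notin\Big\{\frac{\eta_3+\eta_4}4,\ \ \eta_2+\frac{\eta_3}6,\ \
\frac{\lambda_2+\lambda_3}2\Big\}.
\end{equation}
The second condition always holds for the truncated system. It also holds for
the values $c_0^2=1/5$, $\eta_2=4/3$, $\eta_3=10/7$, $\lambda_2=3/5$ which
simulations borrow from kinetic theory, with the vorticity terms
($\eta_4=2$, $\lambda_3=1$) or without them.

\bigbreak
We consider solutions on $\TT^3=(\RR/2\pi\ZZ)^3$. Fix a function $\Phi\ge0$ such
that $\Phi(r)\to\infty$ and $\Phi(r)/r\to0$ as $r\to\infty$, and set
\[
\|f\|_K^2=\sum_{\xi\in\ZZ^3}e^{2K\Phi(|\xi|)}|\hat f(\xi)|^2 .
\]
For $\Phi(r)=\ln(2+r)$ this is the norm of $H^K$. For $\Phi(r)=r^{1/d}$, $d>1$,
it is a Gevrey norm of index $d$ and radius $K$.

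\begin{theo}\label{main}
Under Assumption~$\ref{ass}$, there is a neighborhood $\cO$ of $\uU$ with the
following properties. Let $U_0\in\cO$ be any state such that
\begin{equation}\label{cyclic}
\det(J,\pi J,\pi^2J)\neq0 .
\end{equation}

\textup{i)} The system is not hyperbolic at $U_0$: for some $\xi\in\ZZ^3$, the
matrix $A(U_0,\xi)$ has a non-real eigenvalue.

\textup{ii)} For all $0<K'<K$, there are $C^\infty$ solutions $U_N$ of
\eqref{sys} on $[0,T_N]\times\TT^3$, analytic in $x$, such that as $N\to\infty$
\begin{eqnarray}
&&\|U_N(0)-U_0\|_K\to0,\label{m1}\\
&&T_N\to0,\qquad \|U_N-U_0\|_{L^\infty([0,T_N]\times\TT^3)}\to0,\label{m2}\\
&&\|U_N(T_N)\|_{K'}\to\infty .\label{m3}
\end{eqnarray}
\end{theo}

The states \eqref{cyclic} form an open dense set. Hence the equilibrium itself
is unstable.

\begin{cor}\label{coreq}
Under Assumption~$\ref{ass}$, there are $C^\infty$ solutions $U^i$ on
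$[0,T^i]\times\TT^3$, with $T^i\to0$, such that for every $K>0$
\[
\|U^i(0)-\uU\|_K\to0\qquad\text{and}\qquad\|U^i(T^i)\|_K\to\infty .
\]
\end{cor}

Continuous dependence thus fails whatever loss of regularity is allowed,
although the fluxes remain as small as one wishes. The next result shows that
the diffusion current is responsible. It overlaps with \cite{C2}, and we include
it because it follows from the same computation.

\begin{theo}\label{wp}
Remove from \eqref{cons}, \eqref{relax} the unknown $J$ and its equation.
Suppose that $h>0$, $\eta_0>0$, $\zeta_0\ge0$ and $hp_\rho+np_n\ge0$ at $\uU$,
the other coefficients being arbitrary. There is a neighborhood $\cO$ of $\uU$
such that, for $s>5/2$, the Cauchy problem is locally well posed in $H^s(\TT^3)$
for data with values in $\cO$.
\end{theo}

The method comes from Colin and M\'etivier \cite{CM}. For a Zakharov system,
they saw that a nonzero constant background can move a double root of the
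dispersion relation off the real axis, by an amount which grows with the
frequency. They deduced nonlinear ill-posedness using periodic solutions of one
phase, an unstable first harmonic, and Picard's iteration in exponentially
weighted norms. We follow this plan. Our double root is the speed of the two
shear waves. The new difficulty is that the main effect of the background is to
split it into two \emph{real} roots.

Other ideas are borrowed as well. Cai, Fan and Li \cite{CFL} found that the
equilibrium is not an interior point of the hyperbolicity region of Grad's
non-relativistic 13-moment system. Topological arguments forcing wave speeds to
coincide are classical \cite{AL,Lax}, and the flutter produced by non-symmetric
perturbations of such speeds is known in plasticity \cite{AS}. The passage from
a non-real characteristic to nonlinear instability by means of a shrinking
radius of analyticity is due to M\'etivier \cite{M1}, and to Morisse \cite{Mo}
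in Gevrey classes. We give a short direct proof of the version that we need. The
essential new statement is part i) of Theorem~\ref{main}.

\section{The instability mechanism}

We first compute the dispersion relation. By Lorentz invariance, the principal
symbol at a state $U$ is the symbol at the state at rest with the same
$(\rho,n,\Pi,J,\pi)$, evaluated at the boosted covector and multiplied on both
sides by invertible matrices analytic in $U$. So in this section the fluid is at
rest.

Consider a perturbation proportional to $e^{i(k\cdot x-ct)}$, $|k|=1$, with
amplitudes $\dot X=(\dot\rho,\dot n)$, $\dot\Pi$, $\dot J$, $\dot\pi$, and $v$
for the velocity. Orthogonality to $u$ forces the perturbations of $J^0$ and
$\pi^{0i}$ to be $J\cdot v$ and $(\pi v)_i$. With $p'=(p_\rho,p_n)$,
$\sigma=\langle k\otimes v\rangle$ and $\omega=\frac12(k\otimes v-v\otimes k)$,
the principal part of the system gives
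\begin{equation}\label{symb}
\left\{\begin{aligned}
c\dot\rho&=k\cdot(h+\pi)v,\\
c(\dot n+J\cdot v)&=n\,k\cdot v+k\cdot\dot J,\\
c(h+\pi)v&=(p'\cdot\dot X+\dot\Pi)k+\dot\pi k,\\
c\dot\Pi&=(\zeta_0+\zeta_1\Pi)k\cdot v+\zeta_2\,\pi k\cdot v
 +\ell_1k\cdot\dot J+(k\cdot J)\,\phi_1\cdot\dot X,\\
c\dot J&=\big((\psi_0+\Pi\psi_1)\cdot\dot X+\ell_2\dot\Pi\big)k
 +(\psi_2\cdot\dot X)\pi k+\ell_3\dot\pi k\\
&\qquad+\lambda_1(k\cdot v)J+(\lambda_2\sigma+\lambda_3\omega)J,\\
c\dot\pi&=2(\eta_0+\eta_1\Pi)\sigma+\eta_2(k\cdot v)\pi
 +\langle\pi(\eta_3\sigma-\eta_4\omega)\rangle\\
&\qquad+\ell_4\langle k\otimes\dot J\rangle
 +(\phi_2\cdot\dot X)\langle k\otimes J\rangle .
\end{aligned}\right.
\end{equation}
The matrix multiplying $c$ is invertible near $\uU$, which justifies
\eqref{sys}. To apply the last equation to $k$, we use the identities
\[
\begin{aligned}
\langle k\otimes v\rangle k&=\tfrac12v+\tfrac16(k\cdot v)k,\\
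\langle\pi\sigma\rangle k&=\tfrac14\big(\pi v+(k\cdot\pi k)v\big)
 -\tfrac1{12}\big((k\cdot v)\pi k+(\pi k\cdot v)k\big),\\
-\langle\pi\omega\rangle k&=\tfrac14\big(\pi v-(k\cdot\pi k)v
 -(k\cdot v)\pi k+(\pi k\cdot v)k\big).
\end{aligned}
\]

Let $P$ be the orthogonal projector on $k^\perp$. The background enters through
\[
Q=P\pi P,\qquad b_1=P\pi k,\qquad b_2=PJ,\qquad
\Sigma=(\rho,n,\Pi,k\cdot\pi k,k\cdot J).
\]
Split the unknowns as
\[
v=ak+w,\qquad \dot J=jk+z,\qquad \dot\pi k=qk+y,\qquad w,y,z\in k^\perp .
\]
The two remaining components of $\dot\pi$ occur only on the left of the last
equation of \eqref{symb}. For $c\ne0$ they are determined by the other unknowns.

The six longitudinal unknowns $Y=(\dot\rho,\dot n,a,\dot\Pi,j,q)$ satisfy six
scalar equations. In these, $y$ and $z$ do not occur, and $w$ occurs only
through $B_1=b_1\cdot w$ and $B_2=b_2\cdot w$. They have the form
\begin{equation}\label{long}
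L\,Y=B_1g_1+B_2g_2 ,
\end{equation}
where the matrix $L$ and the vectors $g_1,g_2$ are analytic functions of
$(c,\Sigma)$ alone. At $\underline\Sigma=(\underline\rho,\underline n,0,0,0)$,
the system \eqref{long} is
\begin{equation}\label{long0}
\left\{\begin{aligned}
c\dot\rho&=ha+B_1,\\
c\dot n&=na+j-cB_2,\\
cha&=p'\cdot\dot X+\dot\Pi+q-cB_1,\\
c\dot\Pi&=\zeta_0a+\ell_1j+\zeta_2B_1,\\
cj&=\psi_0\cdot\dot X+\ell_2\dot\Pi+\ell_3q+\tfrac12(\lambda_2+\lambda_3)B_2,\\
cq&=\tfrac43\eta_0a+\tfrac23\ell_4j+(\tfrac16\eta_3+\tfrac12\eta_4)B_1 .
\end{aligned}\right.
\end{equation}
For every $\Sigma$, the transverse equations are
\begin{equation}\label{trans}
\left\{\begin{aligned}
y&=c(hw+Qw+ab_1),\\
cz&=\ell_3y+\tfrac12(\lambda_2-\lambda_3)(k\cdot J)w+(\psi_2\cdot\dot X)b_1
 +(\lambda_1-\tfrac13\lambda_2)ab_2,\\
cy&=\big(\eta_0+\eta_1\Pi+\tfrac14(\eta_3-\eta_4)k\cdot\pi k\big)w
 +\tfrac14(\eta_3+\eta_4)Qw\\
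&\qquad+(\eta_2+\tfrac16\eta_3)ab_1+\tfrac12\ell_4z
 +\tfrac12(\phi_2\cdot\dot X)b_2 .
\end{aligned}\right.
\end{equation}

Suppose that $c\neq0$ and that $L$ is invertible. Then $Y=B_1Y_1+B_2Y_2$ with
$Y_i=L^{-1}g_i$, and the first two equations of \eqref{trans} give $y$ and $z$
in terms of $w$. The third one becomes $Mw=0$, where $M$ is the endomorphism of
$k^\perp$ defined by
\begin{equation}\label{M}
Mw=mw+\beta\,Qw+\sum_{i,l=1}^2m_{il}\,(b_l\cdot w)\,b_i .
\end{equation}
Here, with $\Gamma=c^2-\frac12\ell_3\ell_4$, we have
\[
\begin{aligned}
m&=\Gamma h-\eta_0-\eta_1\Pi-\tfrac14(\eta_3-\eta_4)k\cdot\pi k
 -\tfrac{\ell_4}{4c}(\lambda_2-\lambda_3)k\cdot J,\\
\beta&=\Gamma-\tfrac14(\eta_3+\eta_4),
\end{aligned}
\]
and $m_{il}=G_i(Y_l)$, where $G_1$ and $G_2$ are the linear forms
\[
\begin{aligned}
G_1(Y)&=(\Gamma-\eta_2-\tfrac16\eta_3)a-\tfrac{\ell_4}{2c}\,\psi_2\cdot\dot X,\\
G_2(Y)&=-\tfrac12\phi_2\cdot\dot X-\tfrac{\ell_4}{2c}(\lambda_1-\tfrac13\lambda_2)a .
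\end{aligned}
\]
Therefore \emph{such a number $c$ is a characteristic speed in the direction $k$
if and only if $\det M=0$}. Formula \eqref{M} is exact, and $m$, $\beta$,
$m_{il}$ are analytic functions of $(c,\Sigma)$. We set
\[
\chi=m_{12}-m_{21}.
\]

\begin{ass}\label{ass}
The inequalities \eqref{basic} hold and, at $c=c_0$ and
$\Sigma=\underline\Sigma$,
\[
\det L\neq0,\qquad\beta\neq0,\qquad\chi\neq0 .
\]
\end{ass}

\begin{lem}\label{generic}
Suppose that the $\ell_i$ and $\phi_2$ vanish at $\uU$. Write
$\psi_0=(\psi_\rho,\psi_n)$ and
\[
\cL=\big(c_0^2h-p_\rho h-\zeta_0-\tfrac43\eta_0\big)(c_0^2-\psi_n)
 -p_n(c_0^2n+\psi_\rho h).
\]
Then at $(c_0,\underline\Sigma)$ we have $\det L=\pm c_0^2\cL$ and, if
$\cL\ne0$,
\begin{equation}\label{chi}
\chi=\frac{c_0\,p_n}{\cL}\Big(c_0^2-\eta_2-\frac{\eta_3}6\Big)
\Big(\frac{\lambda_2+\lambda_3}2-c_0^2\Big).
\end{equation}
In general, among the values at $\uU$ of $h$, $n$, $p'$ and the transport
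coefficients which satisfy \eqref{basic}, those which violate
Assumption~$\ref{ass}$ form a closed set of measure zero.
\end{lem}

\begin{proof}
Take $B_1=0$, $B_2=1$ in \eqref{long0} and eliminate $\dot\rho,\dot\Pi,j,q$.
There remains
\[
\begin{aligned}
(c^2-\psi_n)\,c\dot n&=(c^2n+\psi_\rho h)a
 +c\big(\tfrac12(\lambda_2+\lambda_3)-c^2\big),\\
p_n\,c\dot n&=\big(c^2h-p_\rho h-\zeta_0-\tfrac43\eta_0\big)a .
\end{aligned}
\]
This gives the determinant, and
$\cL a=c_0p_n\big(\frac12(\lambda_2+\lambda_3)-c_0^2\big)$ at $c=c_0$. Since
$G_2=0$, we have $\chi=G_1(Y_2)$, which is \eqref{chi}.

In general, $\det L$, $\beta$ and $\chi\det L$ are analytic functions of the
coefficients on the open set \eqref{basic}. This set is connected, as one sees
by letting $\ell_3$ tend to $0$. By the case just treated, none of the three
functions vanishes identically.
\end{proof}

This proves the criterion \eqref{explicit}. If $\zeta_0\ge0$ and
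$hp_\rho+np_n\ge0$, then $\cL<0$ for $\psi_0=0$. As $\cL$ is affine in $\psi_0$,
the condition $\cL\ne0$ then excludes at most one value of the conductivity.

\medbreak
We can now describe the mechanism. At the equilibrium,
$M=h(c^2-c_0^2)\,\mathrm{Id}$, so $c_0$ is a double root in every direction. For
a nearby state and real $c$, write
\begin{equation}\label{dec}
M=\mu\,\mathrm{Id}+\cS+\alpha\,\iota ,
\end{equation}
where $\cS$ is symmetric and trace free, with eigenvalues $\pm|\cS|$, and
$\iota w=k\times w$. Then
\begin{equation}\label{det}
\det M=\mu^2+\alpha^2-|\cS|^2,\qquad |\alpha|=\tfrac12|\chi|\,|b_1\times b_2| .
\end{equation}
The term $\cS$ is of first order in $\pi$ and separates the roots along the real
axis. The term $\alpha$ pushes them into the complex plane, but it is only of
order $|\pi||J|$. So in most directions the roots are real. However, the
topology of the sphere forces $\cS$ to vanish in some direction, and there
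$\alpha$ acts alone.

\begin{rem}
This explains why the earlier analyses did not meet the instability. It is
quadratic in the fluxes, so it is absent from the linearization at equilibrium,
and it needs both $\pi$ and $J$. Moreover, \eqref{cyclic} fails for every state
with a plane of symmetry. Heuristically, a growth rate of order $|\pi||J||\xi|$
overcomes relaxation only at very short wavelengths, so a computation on a
coarse grid need not detect it.
\end{rem}

\begin{rem}
Theorem~\ref{main} says nothing when $\chi=0$. This happens for instance when
$p$ depends on $\rho$ only and $\ell_1,\ell_4,\phi_1,\phi_2$ vanish, so that the
charge does not act back on the principal part of the other equations. We also
do not treat the coupling with Einstein's equations.
\end{rem}

\section{Scheme of the proof}

The first step is part i) of Theorem~\ref{main}.

\begin{prop}\label{p1}
Under Assumption~$\ref{ass}$, if $U_0$ is close enough to $\uU$ and satisfies
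\eqref{cyclic}, there is $\xi\in\ZZ^3$ such that $A(U_0,\xi)$ has a non-real
eigenvalue.
\end{prop}

The proof is in Section~4. We fix such $U_0$ and $\xi$, and write
$A(U)=A(U,\xi)$ and $A_0=A(U_0)$. Let $\gamma>0$ be the largest imaginary part
of an eigenvalue of $A_0$, and $\gamma'<\gamma$ the next largest. Given
$0<K'<K$, we fix $\eps>0$ such that
\begin{equation}\label{eps}
4\eps\le\gamma-\gamma',\qquad 9\eps(K+1)<\gamma K' .
\end{equation}
Rescaling a Jordan basis, we find a basis of $\CC^{14}$ in which
\begin{equation}\label{jordan}
A_0=\Lambda+E,\qquad\Lambda\ \text{diagonal},\qquad|E|\le\eps .
\end{equation}
From now on, $|\cdot|$ is the Hermitian norm which makes this basis orthonormal.
We denote by $r$ a basis vector whose entry in $\Lambda$ has imaginary part
$\gamma$. Constants may depend on all these choices, but not on the parameters
$N$ and $S$ below.

Let $V(t)$ be the solution of $V'=F(V)$, $V(0)=U_0$. It is a spatially constant
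solution of \eqref{sys}. For a large integer $N$, we seek solutions
\begin{equation}\label{ansatz}
U(t,x)=V(t)+W(Nt,N\xi\cdot x),
\end{equation}
where $W(s,\theta)=\sum\hat W_l(s)e^{il\theta}$ is defined for $0\le s\le S$. We
put $T=S/N$. The equation for $W$ is
\begin{equation}\label{eqW}
\D_sW+A_0\D_\theta W=\cN(W),
\end{equation}
where, $V$ being evaluated at $s/N$,
\[
\cN(W)=\big(A_0-A(V+W)\big)\D_\theta W+N^{-1}\big(F(V+W)-F(V)\big).
\]

The first harmonic of the linearized equation is unstable.

\begin{prop}\label{p2}
Let $W^a$ be the solution of
\begin{equation}\label{lin}
\D_sW^a+A(V)\D_\theta W^a=N^{-1}F'(V)W^a,\qquad
W^a_{|s=0}=re^{i\theta}+\overline re^{-i\theta}.
\end{equation}
If $T$ and $1/N$ are small enough, then
$|\hat W^a_1(S)|\ge e^{(\gamma-2\eps)S}$.
\end{prop}

This is also proved in Section~4. The harmonic $l$ may grow $|l|$ times faster
than the first one, so the weights in our norms depend on $l$. Let
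\[
R(s)=1+(\gamma+2\eps)(S-s)
\]
and
\[
\begin{aligned}
\|W\|_{\AAA}&=\sum_l\ \sup_{0\le s\le S}e^{R(s)|l|}|\hat W_l(s)|,\\
\|G\|_{\FF}&=\sum_l\int_0^Se^{R(s)|l|}|\hat G_l(s)|\,ds,\\
\|W\|_{\EE}&=\|W\|_{\AAA}+\|\D_\theta W\|_{\FF}.
\end{aligned}
\]
We denote by $\AAA$, $\FF$, $\EE$ the corresponding complex Banach spaces. The
Fourier coefficients of elements of $\AAA$ and $\EE$ are required to be
continuous in $s$. The next two propositions are proved in Sections~5 and~6.

\begin{prop}\label{p3}
The solution of $\D_sW+A_0\D_\theta W=G$ satisfies
\[
\|W\|_{\EE}\le(1+\eps^{-1})
\Big(\sum_le^{R(0)|l|}|\hat W_l(0)|+\|G\|_{\FF}\Big).
\]
\end{prop}

\begin{prop}\label{p4}
There are $\varrho_0>0$ and $C$ such that, for $T\le\varrho_0$ and
$\varrho\le\varrho_0$, the map $\cN$ is holomorphic from the ball
$\|W\|_\EE\le\varrho$ to $\FF$, vanishes at $0$, and satisfies on this ball
\[
\|\cN(W)-\cN(\widetilde W)\|_{\FF}\le C(\varrho+T)\|W-\widetilde W\|_{\EE}.
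\]
\end{prop}

\begin{cor}\label{cor}
There are $c_1>0$ and $T_0>0$ with the following property. If $T\le T_0$ and
\[
|\delta|<\delta_0:=c_1e^{-(\gamma+2\eps)S},
\]
then \eqref{eqW} has a solution $W\in\EE$ with initial value
$\delta(re^{i\theta}+\overline re^{-i\theta})$, and
\begin{equation}\label{schwarz}
\|W\|_{\EE}\le|\delta|/\delta_0,\qquad
\|W-\delta W^a\|_{\EE}\le2(|\delta|/\delta_0)^2 .
\end{equation}
It is real when $\delta$ is real.
\end{cor}

\begin{proof}
Choose $\varrho\le\min(1,\varrho_0)$ and $T_0\le\varrho_0$ such that
$(1+\eps^{-1})C(\varrho+T_0)\le1/2$. Let $\delta$ be complex. By
Proposition~\ref{p3}, the solution of $\D_sW+A_0\D_\theta W=0$ with the given
initial value has norm at most $C'|\delta|e^{(\gamma+2\eps)S}$. This is at most
$\varrho/2$ if $c_1$ is small. Propositions~\ref{p3} and~\ref{p4} then show that
Duhamel's formula defines a contraction of the ball of radius $\varrho$ in
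$\EE$.

The Picard iterates starting from $0$ are holomorphic in $\delta$, are real for
real $\delta$, and converge uniformly. So the solution is a holomorphic function
of $\delta$ with values in $\EE$, bounded by $1$ and equal to $0$ at $\delta=0$.
Its derivative at $\delta=0$ solves \eqref{lin}, hence is $W^a$. Schwarz's
lemma, applied first to $W$ and then to $W-\delta W^a$, gives \eqref{schwarz}.
\end{proof}

The main results follow from these statements.

\begin{proof}[Proof of Theorem~$\ref{main}$]
Part i) is Proposition~\ref{p1}. For part ii), put $\Phi_N=\Phi(N|\xi|)$ and
choose
\[
S=\frac{K+1}\gamma\,\Phi_N,\qquad T_N=\frac SN,\qquad
\delta=e^{-(\gamma+7\eps)S}.
\]
Then $S\to\infty$, $T_N\to0$ and $\delta/\delta_0=c_1^{-1}e^{-5\eps S}\to0$. For
large $N$, Corollary~\ref{cor} and \eqref{ansatz} give a real solution $U_N$ of
\eqref{sys} on $[0,T_N]\times\TT^3$. It is analytic in $x$ because $R\ge1$, and
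the equation then shows that it is $C^\infty$ in $t$.

The initial perturbation has only the frequencies $\pm N\xi$, so
\[
\|U_N(0)-U_0\|_K\le C\delta e^{K\Phi_N}\le Ce^{-\Phi_N}.
\]
This proves \eqref{m1}. By \eqref{schwarz},
$|U_N-U_0|\le C(T_N+e^{-5\eps S})$, which proves \eqref{m2}. Finally, the
Fourier coefficient of $U_N(T_N)$ at $N\xi$ is $\hat W_1(S)$.
Proposition~\ref{p2} and \eqref{schwarz} give, for large $N$,
\[
|\hat W_1(S)|\ge\delta e^{(\gamma-2\eps)S}-2c_1^{-2}e^{-10\eps S}
\ge\tfrac12e^{-9\eps S}.
\]
Therefore
\[
\|U_N(T_N)\|_{K'}\ge C^{-1}
\exp\Big(\big(K'-9\eps(K+1)/\gamma\big)\Phi_N\Big),
\]
which tends to infinity by \eqref{eps}.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{coreq}$]
The polynomial in \eqref{cyclic} is not identically zero: take
$\pi=\mathrm{diag}(1,0,-1)$ and $J=(1,1,1)$. So there are states $U_0^i\to\uU$
which satisfy \eqref{cyclic}. For $i\ge2$, apply Theorem~\ref{main} at $U_0^i$
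with $K=i$ and $K'=1/i$. Take $N$ so large that $T_N\le1/i$,
$\|U_N(0)-U_0^i\|_i\le1/i$ and $\|U_N(T_N)\|_{1/i}\ge i$, and let $U^i=U_N$,
$T^i=T_N$. The result follows since the norms increase with $K$.
\end{proof}

\section{The linear instability}

We begin with a state at rest, at a small distance $d$ from $\uU$. In this
section $\underline h$ is the value of $h$ at $\uU$. By Assumption~\ref{ass},
there is a closed disc $\Omega\subset\CC$ centered at $c_0$, of radius at most
$c_0/4$, such that $\det L$, $\beta$ and $\chi$ do not vanish for $c\in\Omega$,
for all $k\in S^2$ and all small $d$. The map $M$ is holomorphic in $c$ and
\begin{equation}\label{close}
M=\underline h(c^2-c_0^2)\,\mathrm{Id}+O(d),\qquad
\D_cM=2\underline hc\,\mathrm{Id}+O(d),
\end{equation}
uniformly on $\Omega\times S^2$. Let $I=\Omega\cap\RR$. In the notation of
\eqref{dec}, we have on $I\times S^2$, for small $d$,
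\begin{equation}\label{slopes}
\D_c\mu\ge\underline hc_0,\qquad|\D_c\cS|\le\tfrac12\underline hc_0 .
\end{equation}

\begin{lem}\label{axis}
If $d$ is small, there is $(c_*,k_*)\in I\times S^2$ at which $\mu=0$ and
$\cS=0$.
\end{lem}

\begin{proof}
By \eqref{close} and \eqref{slopes}, the function $\mu(\cdot,k)$ changes sign on
$I$ and has a unique zero $c(k)$, which depends continuously on $k$. Then
$\cS(c(k),k)$ is a continuous field of symmetric trace free endomorphisms of the
tangent planes $k^\perp=T_kS^2$. If it never vanished, the eigenspaces of its
positive eigenvalue would form a continuous field of tangent lines on $S^2$.
Since $S^2$ is simply connected, this would give a continuous unit tangent
vector field, which does not exist.
\end{proof}

\begin{lem}\label{skew}
If \eqref{cyclic} holds, then $\alpha(c_*,k_*)\neq0$.
\end{lem}

\begin{proof}
Suppose that $\alpha=0$ at this point, so that $M=0$. Since $\chi\ne0$, it
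follows from \eqref{det} that $b_1$ and $b_2$ are linearly dependent. Choose a
unit vector $e\in k_*^\perp$ orthogonal to both. By \eqref{M},
\[
0=Me=me+\beta Qe .
\]
As $\beta\neq0$, the vector $Qe$ is parallel to $e$. Moreover
$k_*\cdot\pi e=b_1\cdot e=0$, so that $\pi e=Qe$. Thus $e$ is an eigenvector of
$\pi$, and $J\cdot e=b_2\cdot e=0$. The vectors $J$, $\pi J$, $\pi^2J$ then all
lie in the plane $e^\perp$, which contradicts \eqref{cyclic}.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{p1}$]
{\bf a)} Suppose first that $U_0$ is at rest, and take $k=k_*$. By
Lemma~\ref{axis} and \eqref{slopes}, for $c\in I$,
\[
|\mu|\ge\underline hc_0|c-c_*|,\qquad|\cS|\le\tfrac12\underline hc_0|c-c_*| .
\]
So \eqref{det} gives $\det M>0$ for $c\in I\setminus\{c_*\}$. At $c_*$ we have
$\det M=\alpha^2>0$, by Lemma~\ref{skew}. Hence $\det M$ has no zero on $I$. On
the other hand, \eqref{close} and Rouch\'e's theorem show that it has two zeros
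in $\Omega$. They are non-real characteristic speeds in the direction $k_*$.

\medbreak
{\bf b)} For a moving state we use a theorem of G\aa rding \cite{Ga}. A
homogeneous polynomial $\mathcal P$ is called hyperbolic in the direction $\nu$
if $\mathcal P(\nu)\neq0$ and $\tau\mapsto\mathcal P(\zeta+\tau\nu)$ has only
real roots for every real $\zeta$. The theorem states that $\mathcal P$ is then
hyperbolic in every direction of the connected component of $\nu$ in
$\{\mathcal P\neq0\}$.

Let $\mathcal P$ be the characteristic determinant of \eqref{sys} at $U_0$. For
$U_0$ near $\uU$, it does not vanish on a fixed ball around the covector $dt$,
and this ball contains the time covector of the rest frame of $U_0$. By a) and
Lorentz invariance, $\mathcal P$ is not hyperbolic in the latter direction.
Therefore it is not hyperbolic in the direction $dt$. This means that
$A(U_0,\xi)$ has a non-real eigenvalue for some real $\xi$. The set of such
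$\xi$ is an open cone, so it meets $\ZZ^3$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{p2}$]
Since $V(s/N)-U_0=O(T)$, the coefficient $Z=\hat W_1^a$ satisfies
\[
Z'=\big(-i\Lambda+B(s)\big)Z,\qquad Z(0)=r,
\]
with $|B(s)|\le\eps+C(T+1/N)\le2\eps$. Write $Z=Z_++Z_-$, where $Z_+$ collects
the coordinates whose entries in $\Lambda$ have imaginary part $\gamma$. The
function $f=|Z_+|^2-|Z_-|^2$ satisfies $f(0)=1$ and, by \eqref{eps},
\[
f'\ge(2\gamma-4\eps)|Z_+|^2-(2\gamma'+4\eps)|Z_-|^2\ge(2\gamma-4\eps)f .
\]
Hence $|Z(S)|^2\ge f(S)\ge e^{2(\gamma-2\eps)S}$.
\end{proof}

\section{The linear equation}

\begin{proof}[Proof of Proposition~$\ref{p3}$]
The matrix $A_0$ is real, so the imaginary parts of all its eigenvalues lie in
$[-\gamma,\gamma]$. By \eqref{jordan},
\[
|e^{-ilsA_0}|\le e^{(\gamma+\eps)|l|s}\qquad(l\in\ZZ,\ s\ge0).
\]
Put $w_l(s)=e^{R(s)|l|}|\hat W_l(s)|$ and $g_l(s)=e^{R(s)|l|}|\hat G_l(s)|$.
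Since $R'=-(\gamma+2\eps)$, Duhamel's formula gives
\[
w_l(s)\le e^{-\eps|l|s}w_l(0)+\int_0^se^{-\eps|l|(s-s')}g_l(s')\,ds' .
\]
Thus $\sup w_l$ and $\eps|l|\int_0^Sw_l\,ds$ are both bounded by
$w_l(0)+\int_0^Sg_l\,ds$. It remains to sum over $l$.
\end{proof}

We now turn to the symbol of the system without diffusion, which has 11
unknowns. Here $c_0^2=\eta_0/h$. The computation of Section~2 applies after
deleting $J$, $\dot J$ and their equation. Since $b_2=0$, \emph{the map $M$ in
\eqref{M} is symmetric}. We deduce a symmetrizer from this fact.

\begin{prop}\label{symm}
Under the hypotheses of Theorem~$\ref{wp}$, there are a neighborhood $\cO$ of
$\uU$ and a real, symmetric, positive definite matrix $H(U,\xi)$, smooth on
$\cO\times S^2$, such that $A(U,\xi)H(U,\xi)$ is symmetric.
\end{prop}

\begin{proof}
The required properties are preserved by convex combinations. By a partition of
unity on $S^2$, it is enough to construct $H$ near a point $(\uU,\xi_0)$. We
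write $A=A(U,\xi)$.

\medbreak
{\bf a)} At $\uU$, the system \eqref{long0} without $j$ and its equation has
determinant $\pm hc^3(c^2-c_L^2)$, where
\[
hc_L^2=hp_\rho+np_n+\zeta_0+\tfrac43\eta_0>hc_0^2 .
\]
So $\pm c_L$ are eigenvalues of $A(\uU,\xi_0)$, and $L$ is invertible at
$\pm c_0$. Each of $\pm c_0$ has a two-dimensional eigenspace, parametrized by
$w$.

Next, for any state at rest, \eqref{symb} holds with $c=0$ as soon as $v=0$ and
$(p'\cdot\dot X+\dot\Pi)k+\dot\pi k=0$. These are three independent conditions
on the eight unknowns $(\dot X,\dot\Pi,\dot\pi)$. Boosting, we get for all
$(U,\xi)$ near $(\uU,\xi_0)$ a smooth five-dimensional space of eigenvectors of
$A$, for the eigenvalue $\sum\xi_ju^j/u^0$.

At $(\uU,\xi_0)$ these five eigenspaces have total dimension at least
$1+1+2+2+5=11$. Hence they span $\RR^{11}$, and $\pm c_L$ are simple. Let $H_0$
be the sum of the orthogonal projectors on the five-dimensional space and on the
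two eigenlines which continue those of $\pm c_L$. Then $H_0$ is smooth, and
$AH_0$ is symmetric.

\medbreak
{\bf b)} Let $\Omega_\pm$ be small discs centered at $\pm c_0$, and let
$\tau\in\Omega_\pm$. If $(\tau',\xi')$ is the image of $(\tau,\xi)$ in the rest
frame of $U$, put $c=\tau'/(\xi'\cdot\xi')^{1/2}$ and
$k=\xi'/(\xi'\cdot\xi')^{1/2}$. These functions are holomorphic in $\tau$, and
$k$ is close to $\xi_0$ when $(U,\xi)$ is close to $(\uU,\xi_0)$. Choose an
orthonormal basis of $k^\perp$ which is real analytic in $k$ near $\xi_0$, and
extend it holomorphically. In this basis $M(\tau)$ is a symmetric $2\times2$
matrix.

The elimination of Section~2 expresses all the amplitudes in terms of $w$. It
gives an $11\times2$ matrix $Z(\tau)$ of rank two, and an $11\times2$ matrix
$Z_1(\tau)$, such that
\[
(\tau-A)Z(\tau)=Z_1(\tau)M(\tau).
\]
The matrices $Z$, $Z_1$, $M$ are holomorphic in $\tau$, real for real $\tau$,
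and smooth in $(U,\xi)$. Near $(\uU,\xi_0)$, the matrix $M$ is invertible on
$\D\Omega_\pm$. Define
\[
H_\pm=\pm\frac1{2\pi i}\oint_{\D\Omega_\pm}Z\,M^{-1}\,{}^tZ\,d\tau .
\]
These matrices are real, symmetric and smooth. Since $Z_1\,{}^tZ$ is
holomorphic,
\[
AH_\pm=\pm\frac1{2\pi i}\oint_{\D\Omega_\pm}\tau\,Z\,M^{-1}\,{}^tZ\,d\tau ,
\]
which is symmetric as well. At $(\uU,\xi_0)$ we have
$M=h(\tau^2-c_0^2)\,\mathrm{Id}$, so
\[
H_\pm=(2hc_0)^{-1}Z(\pm c_0)\,{}^tZ(\pm c_0).
\]
This matrix is non-negative, and its range is the eigenspace of $\pm c_0$. By
a), the sum $H=H_0+H_++H_-$ is positive definite at $(\uU,\xi_0)$, hence in a
neighborhood of this point.
\end{proof}

\section{End of proofs}

\begin{proof}[Proof of Proposition~$\ref{p4}$]
Because $R>0$, we have $e^{R|l+l'|}\le e^{R|l|}e^{R|l'|}$. So, for scalar
functions,
\[
\|fg\|_{\AAA}\le\|f\|_{\AAA}\|g\|_{\AAA},\qquad
\|fg\|_{\FF}\le\|f\|_{\AAA}\|g\|_{\FF},\qquad
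\|f\|_{\FF}\le S\|f\|_{\AAA}.
\]
In particular $\AAA$ is a Banach algebra. The function $V(s/N)-U_0$ does not
depend on $\theta$, and its norm in $\AAA$ is $O(T)$. If $\varrho_0$ is small,
the power series of $A$ and $F$ at $U_0$ therefore converge in $\AAA$ at $V+W$.
They define holomorphic functions of $W$ and, with constants independent of $S$
and $N$,
\[
\begin{gathered}
\|A(V+W)-A_0\|_{\AAA}\le C(\varrho+T),\\
\|A(V+W)-A(V+\widetilde W)\|_{\AAA}+\|F(V+W)-F(V+\widetilde W)\|_{\AAA}
\le C\|W-\widetilde W\|_{\AAA}.
\end{gathered}
\]
Consequently,
\[
\begin{aligned}
\|\cN(W)-\cN(\widetilde W)\|_{\FF}
&\le C(\varrho+T)\|\D_\theta(W-\widetilde W)\|_{\FF}\\
&\quad+C\|W-\widetilde W\|_{\AAA}\|\D_\theta\widetilde W\|_{\FF}
 +C\frac SN\|W-\widetilde W\|_{\AAA}.
\end{aligned}
\]
Since $\|\D_\theta\widetilde W\|_\FF\le\varrho$ and $S/N=T$, this is the stated
estimate. The equality $\cN(0)=0$ is clear.
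\end{proof}

\begin{proof}[Proof of Theorem~$\ref{wp}$]
We use the classical theorem on symmetrizable systems; see
\cite[Chapter~5]{Ta} or \cite[Chapter~7]{M2}. Suppose that a system \eqref{sys}
has smooth coefficients on an open set $\cO$, and that there is a symmetric
positive definite matrix, smooth on $\cO\times S^2$, whose product with
$A(U,\xi)$ is symmetric. Then for $s>5/2$, every initial value in $H^s(\TT^3)$
with values in $\cO$ gives a unique solution in $C^0([0,T];H^s)$, for some
$T>0$, and this solution depends continuously on the initial value. By
Proposition~\ref{symm}, $H^{-1}$ is such a matrix, since
$H^{-1}A=H^{-1}(AH)H^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} V.~I. Alshits, J. Lothe, \emph{Elastic waves in triclinic crystals
I}, Sov. Phys. Crystallogr. 24 (1979).

\bibitem{AS} L. An, D.~G. Schaeffer, \emph{The flutter instability in granular
flow}, J. Mech. Phys. Solids 40 (1992).

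\bibitem{BDHNR} F.~S. Bemfica, M.~M. Disconzi, V. Hoang, J. Noronha, M. Radosz,
\emph{Nonlinear constraints on relativistic fluids far from equilibrium}, Phys.
Rev. Lett. 126 (2021).

\bibitem{BDN} F.~S. Bemfica, M.~M. Disconzi, J. Noronha, \emph{Causality of the
Einstein--Israel--Stewart theory with bulk viscosity}, Phys. Rev. Lett. 122
(2019).

\bibitem{CFL} Z. Cai, Y. Fan, R. Li, \emph{On hyperbolicity of 13-moment
system}, Kinet. Relat. Models 7 (2014).

\bibitem{CM} T. Colin, G. M\'etivier, \emph{Instabilities in Zakharov
equations}, arXiv preprint (2006).

\bibitem{C1} I. Cordeiro, F.~S. Bemfica, E. Speranza, J. Noronha,
\emph{Nonlinear causality of Israel--Stewart theory with diffusion}, preprint
(2025).

\bibitem{C2} I. Cordeiro, F.~S. Bemfica, E. Speranza, J. Noronha,
\emph{Nonlinear causality and strong hyperbolicity of baryon-rich
Israel--Stewart hydrodynamics}, preprint (2025).

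\bibitem{DGJ} G.~S. Denicol, C. Gale, S. Jeon, A. Monnai, B. Schenke, C. Shen,
\emph{Net-baryon diffusion in fluid-dynamic simulations of relativistic
heavy-ion collisions}, Phys. Rev. C 98 (2018).

\bibitem{DNMR} G.~S. Denicol, H. Niemi, E. Moln\'ar, D.~H. Rischke,
\emph{Derivation of transient relativistic fluid dynamics from the Boltzmann
equation}, Phys. Rev. D 85 (2012).

\bibitem{Di} M.~M. Disconzi, \emph{Recent developments in mathematical aspects
of relativistic fluids}, Living Rev. Relativ. 27 (2024).

\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J.
Math. Mech. 8 (1959).

\bibitem{HL1} W.~A. Hiscock, L. Lindblom, \emph{Stability and causality in
dissipative relativistic fluids}, Ann. Physics 151 (1983).

\bibitem{HL2} W.~A. Hiscock, L. Lindblom, \emph{Nonlinear pathologies in
relativistic heat-conducting fluid theories}, Phys. Lett. A 131 (1988).

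\bibitem{IS} W. Israel, J.~M. Stewart, \emph{Transient relativistic
thermodynamics and kinetic theory}, Ann. Physics 118 (1979).

\bibitem{Lax} P.~D. Lax, \emph{The multiplicity of eigenvalues}, Bull. Amer.
Math. Soc. 6 (1982).

\bibitem{M1} G. M\'etivier, \emph{Remarks on the well-posedness of the nonlinear
Cauchy problem}, Contemp. Math. 368 (2005).

\bibitem{M2} G. M\'etivier, \emph{Para-differential Calculus and Applications to
the Cauchy Problem for Nonlinear Systems}, Edizioni della Normale, Pisa, 2008.

\bibitem{Mo} B. Morisse, \emph{On hyperbolicity and Gevrey well-posedness. Part
one: the elliptic case}, Ann. H. Lebesgue 3 (2020).

\bibitem{Ol} T.~S. Olson, \emph{Stability and causality in the Israel--Stewart
energy frame theory}, Ann. Physics 199 (1990).

\bibitem{Ta} M.~E. Taylor, \emph{Pseudodifferential Operators and Nonlinear
PDE}, Birkh\"auser, 1991.

\end{thebibliography}

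\end{document}
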